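\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
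\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Harder-Narasimhan types of modifications and extensions]{On Harder-Narasimhan types of Hecke modifications and extensions on algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effect of Hecke modifications on the Harder-Narasimhan stratification of $G$-bundles on a smooth projective curve. Our main result determines all pairs of strata which are related by a modification of a given type and computes the dimension of the space of such modifications, for every reductive group and in every characteristic. The list of pairs is the same for all curves of positive genus. For $\GL_n$ our criterion consists of explicit inequalities, which also classify the triples of Harder-Narasimhan polygons in short exact sequences of vector bundles.
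\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}$ $

Extensions and Hecke modifications are the two basic ways to build new vector bundles on a curve from old ones. Their analogues for a reductive group $G$ underlie the Eisenstein series and the Hecke operators on the stack $\Bun_G$ of $G$-bundles. On the other hand, the basic discrete invariant of a $G$-bundle is its Harder-Narasimhan (HN) type. The purpose of this paper is to answer the following questions for an arbitrary smooth projective curve $X$:
\begin{enumerate}[label=(\alph*)]
\item\label{qa} Which pairs of HN types are related by a Hecke modification of a given type?
\item\label{qb} Which triples of HN polygons occur in a short exact sequence of vector bundles?
\end{enumerate}

On the projective line, question \ref{qb} is answered by Schlesinger \cite{Sl} and Lin-Lysek \cite{LL}, while Alvarenga-Mo\c{c}o \cite{AM} classify the minuscule modifications of vector bundles. On elliptic curves, Boozer \cite{Bo} computes modifications in rank two, Alvarenga \cite{Al} gives an algorithm for Hecke operators over finite fields, and Chirvasitu \cite{Ch} treats certain classes of extensions. In higher genus, the case of \ref{qb} with three stable bundles is Lange's conjecture \cite{La}, proved by Russo-Teixidor i Bigas \cite{RT}; see also Ballico-Russo \cite{BR}. Teixidor i Bigas \cite{Te} extends this result to longer filtrations on a generic curve, and Hitching-Zamora \cite{HZ} treat full flags in rank three. To our knowledge, neither question has been answered for arbitrary HN types on curves of higher genus.

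Both questions also arise on the Fargues-Fontaine curve, where a vector bundle is determined by its HN polygon. There, extensions are classified inductively by Chen-Tong \cite{CT} and Hong \cite{Ho1}, following Birkbeck et al.\ \cite{BFH}. Modifications of semistable $G$-bundles are classified by Chen-Fargues-Shen \cite{CFS} and Viehmann \cite{Vi}, and minuscule modifications of arbitrary vector bundles are classified inductively by Hong \cite{Ho2}. The inductive arguments do not carry over to algebraic curves of positive genus. Indeed, the HN strata then have moduli, so the bundle produced in one step need not be the one required by the next step.

Let us introduce the notations for our main result. We fix a point $x\in X$ and a dominant cocharacter $\mu$ of $G$. We take standard parabolic subgroups $P,P'$ with Levi subgroups $M,M'$, along with degrees $\nu\in\pi_1(M)$ and $\nu'\in\pi_1(M')$. Our main object is the stack
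\[\Hk_\mu(\nu,\nu')\]
which classifies a $P$-bundle and a $P'$-bundle with semistable Levi bundles of degrees $\nu$ and $\nu'$, together with a modification of type $\mu$ at $x$ between the induced $G$-bundles. If $\nu$ and $\nu'$ are HN types, its points are the modifications of type $\mu$ between the two corresponding strata. We do not assume that $\nu$ and $\nu'$ are dominant, so that question \ref{qb} is included in the case $\mu=0$.

The degree $\nu$ has a slope $\bar\nu$, which is a rational cocharacter central in $M$. We write $\fl{\nu}$ for the largest cocharacter which lifts $\nu$ and lies below $\bar\nu$ in the dominance order of $M$. In addition, we write $\Sigma(\mu)$ for the set of cocharacters which lie in the convex hull of the Weyl orbit of $\mu$ and are congruent to $\mu$ modulo the coroot lattice.

\begin{theorem}\label{intro main}
Assume that $X$ has positive genus. The stack $\Hk_\mu(\nu,\nu')$ is nonempty if and only if there exists an element $w$ of the Weyl group, of minimal length in $W_MwW_{M'}$, with
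\begin{equation}\label{criterion}
w\fl{\nu'}-\fl{\nu}\ \in\ \Sigma(\mu)+\sum_{\alpha}\N\alpha^\vee ,
\end{equation}
where $\alpha$ runs over the roots of $P\cap wP'^-w^{-1}$ and $P'^-$ denotes the opposite of $P'$.
\end{theorem}

In particular, the answer depends neither on the curve nor on the characteristic. Theorem \ref{main} gives a more complete statement, which includes a formula for the dimension of $\Hk_\mu(\nu,\nu')$, the case of genus $0$, and a variant with stable Levi bundles in genus at least $2$. These results concern the existence of some pair of bundles in the given strata; the modifications of an individual bundle depend on more than its HN type.

As an illustration, take $G=\GL_5$ and $\mu=(1,1,0,0,0)$ with
\[\bar\nu=\left(\tfrac12,\tfrac12,0,0,0\right)\quad\text{and}\quad \bar\nu'=\left(\tfrac23,\tfrac23,\tfrac23,\tfrac12,\tfrac12\right).\]
We find $\fl{\nu}=(0,1,0,0,0)$ and $\fl{\nu'}=(0,1,1,0,1)$, so \eqref{criterion} holds with $w=1$. Hence every curve of positive genus carries vector bundles $\Ecal\subset\Ecal'$ with these HN slopes and $\Ecal'/\Ecal\simeq k(x)^{\oplus2}$, although the two polygons have no breakpoints with the same abscissa.

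For $G=\GL_n$, Theorem \ref{GLn} converts \eqref{criterion} into a system of inequalities. We state here its consequence for question \ref{qb}. A set $Y$ of positions in a matrix is called a \emph{staircase} if, along with $(i,j)$, it contains all positions $(i',j')$ with $i'\geq i$ and $j'\leq j$.

\begin{theorem}\label{intro extension}
Assume that $X$ has positive genus, and take three HN polygons whose ranks and degrees are compatible with a short exact sequence
\[0\longrightarrow\Dcal\longrightarrow\Ecal\longrightarrow\Fcal\longrightarrow0.\]
List the sides of the polygon for $\Dcal$, followed by those for $\Fcal$, with ranks $r_i$ and slopes $\nu_i$. List the sides of the polygon for $\Ecal$ with ranks $r'_j$ and slopes $\nu'_j$. A short exact sequence of vector bundles with these polygons exists on $X$ if and only if there is a matrix of nonnegative integers, with row sums $r_i$ and column sums $r'_j$, such that every staircase $Y$ satisfies
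\[\sum_j\ce{q_j\nu'_j}\ \leq\ \sum_i\fl{p_i\nu_i},\]
where $p_i$ and $q_j$ denote the sums of the entries at the positions of $Y$ in row $i$ and in column $j$.
\end{theorem}

\subsection{Outline of the proof}$ $

At the generic point of $X$, the two parabolic reductions have a relative position $w$. We refine them to Borel reductions in the same position. Their degrees $\lambda$ and $\lambda'$ are subject to two kinds of constraints: semistability imposes $\lambda\leq\fl{\nu}$ and $\lambda'\leq\fl{\nu'}$, while the geometry of the affine Grassmannian restricts $w\lambda'-\lambda$. Together these yield the necessity of \eqref{criterion}.

For the converse, we first realize the local constraint by an explicit pair of bundles, whose Levi bundles may be very unstable. We then twist both bundles at once by torsors under the intersection of the two Borel subgroups. This operation preserves $\mu$, $\lambda$ and $\lambda'$. As $w$ is minimal, it can move either Levi bundle to an arbitrary bundle with a Borel reduction of the given degree. A tangent space computation shows that some such bundle is semistable. Each of the two semistability conditions thus holds on a dense open substack, so they hold simultaneously. This density also reduces the dimension formula to the case of Borel subgroups, which we handle with Bott-Samelson varieties.

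The comparison of two reductions through their generic position is a standard tool, used for instance by Schieder \cite{Sc}. Our twisting argument is a two-sided counterpart of a lifting property for extensions of modifications on the Fargues-Fontaine curve, due to Chen-Tong \cite{CT} and applied to unstable bundles by Hong \cite[\S3.1]{Ho2}. The cocharacter $\fl{\nu}$ is an analogue of the best integral approximation of a Newton point used by Hamacher-Viehmann \cite{HV}.

\subsection{Notations and conventions}$ $

We work with the following objects:
\begin{itemize}
\item $X$ is a smooth connected projective curve of genus $g$ over an algebraically closed field $k$, with function field $F$ and a fixed closed point $x$.
\item For a closed point $y$, we write $\Ocal_y\simeq k[[t]]$ for the completed local ring and $K_y$ for its fraction field.
\item $G$ is a connected reductive group over $k$, with Borel subgroup $B=TU$, Weyl group $W$ and cocharacter lattice $\Lambda=X_*(T)$.
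\item $\Phi$, $\Phi^\pm$ and $\Delta$ are the sets of roots, positive or negative roots, and simple roots, while $\rho$ is the half sum of the positive roots.
\end{itemize}
For a standard Levi subgroup $M$, we denote the corresponding objects by $B_M$, $U_M$, $W_M$, $\Phi_M$, $\Delta_M$ and $\rho_M$. For $w\in W$ we put $\Phi_w:=\Phi^+\cap w\Phi^-$ and ${}^wH:=wHw^{-1}$. The set $\N$ contains $0$. All stacks are locally of finite type over $k$, and locally closed subsets carry their reduced structure. We often use the fact that a representable morphism whose geometric fibers are all nonempty of dimension $e$ has a source of dimension $e$ more than its target.

\section{Preliminaries}

This section collects the standard facts on principal bundles and affine Grassmannians that enter our argument.

\subsection{Semistability and the Harder-Narasimhan stratification}$ $

\begin{prop}[{\cite{DS}}]\label{DS}
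Let $P$ be a standard parabolic subgroup with Levi subgroup $M$.
\begin{enumerate}[label=(\arabic*)]
\item Every $P$-bundle on $X$ is trivial at the generic point.
\item For every integer $N$, each $M$-bundle on $X$ has a $B_M$-reduction whose degree $\lambda\in\Lambda$ satisfies $\pair{\alpha}{\lambda}<-N$ for all $\alpha\in\Phi_M^+$.
\end{enumerate}
\end{prop}

The \emph{degree} of an $M$-bundle is the common image in $\pi_1(M)=\Lambda/\Z\Delta_M^\vee$ of the degrees of its $B_M$-reductions.

\begin{defn}
Let $\nu$ be an element of $\pi_1(M)$.
\begin{enumerate}[label=(\arabic*)]
\item The \emph{slope} of $\nu$ is the unique $\bar\nu\in\Lambda_\Q$ orthogonal to $\Delta_M$ such that each lift $\lambda\in\Lambda$ of $\nu$ satisfies
\[\bar\nu-\lambda=\sum_{\alpha\in\Delta_M}c_\alpha\alpha^\vee\quad\text{with }c_\alpha\in\Q.\]
\item The lift $\lambda$ is \emph{admissible} if all $c_\alpha$ are nonnegative, and \emph{strictly admissible} if all $c_\alpha$ are positive.
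\item We write $\fl{\nu}$ for the unique lift with all $c_\alpha\in[0,1)$, and $\fl{\nu}^s$ for the unique lift with all $c_\alpha\in(0,1]$.
\item An $M$-bundle of degree $\nu$ is \emph{semistable} (resp.\ \emph{stable}) if the degree of each of its $B_M$-reductions is admissible (resp.\ strictly admissible).
\end{enumerate}
\end{defn}

\begin{remark}
The admissible lifts form the set $\fl{\nu}-\N\Delta_M^\vee$, and the strictly admissible lifts form the set $\fl{\nu}^s-\N\Delta_M^\vee$. Our definition of (semi)stability agrees with the usual one, since every parabolic reduction can be refined to a Borel reduction; see \cite[\S2.2]{Sc}.
\end{remark}

\begin{prop}[{\cite{Be}, \cite[\S2.3]{Sc}, \cite{He}}]\label{HN}
The following statements hold in every characteristic:
\begin{enumerate}[label=(\arabic*)]
\item The semistable locus and the stable locus are open in $\Bun_G$.
\item Every $G$-bundle has a unique reduction to a standard parabolic subgroup whose Levi bundle is semistable, of a degree $\nu\in\pi_1(M)$ with $\pair{\alpha}{\bar\nu}>0$ for all $\alpha\in\Delta\setminus\Delta_M$.
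\end{enumerate}
\end{prop}

We refer to this reduction as the \emph{canonical reduction}, and to its degree as the \emph{HN type}.

\subsection{Semi-infinite orbits in the affine Grassmannian}$ $

In this subsection we put $\Ocal=k[[t]]$, $K=k((t))$ and $\Gr=G(K)/G(\Ocal)$.

\begin{defn}
Let $\ell=hG(\Ocal)$ and $\ell'=h'G(\Ocal)$ be points of $\Gr$.
\begin{enumerate}[label=(\arabic*)]
\item We say that $(\ell,\ell')$ has \emph{type} $\mu$ if $h^{-1}h'$ lies in $G(\Ocal)t^{-\mu}G(\Ocal)$.
\item For $w\in W$, we define $d_w(\ell)$ to be the unique $\lambda\in\Lambda$ with $h\in{}^wU(K)\,t^{-\lambda}G(\Ocal)$.
\end{enumerate}
\end{defn}

\begin{prop}[{\cite[Theorem 3.2]{MV}, \cite[\S5.3]{Zh}}]\label{MV}
Fix $\ell\in\Gr$, $w\in W$ and $\sigma\in\Lambda$. The locus of points $\ell'$ such that $(\ell,\ell')$ has type $\mu$ and $d_w(\ell')-d_w(\ell)=w\sigma$ is nonempty if and only if $\sigma$ lies in $\Sigma(\mu)$. In this case it has dimension $\pair{\rho}{\mu-\sigma}$.
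\end{prop}

\begin{remark}
The cited results concern the base point $\ell$ and $w=1$. The general case follows by translating with ${}^wB(K)$ and conjugating with $w$.
\end{remark}

Given a reduced expression $w=s_{\alpha_1}\cdots s_{\alpha_m}$, we put $w_i:=s_{\alpha_1}\cdots s_{\alpha_i}$ and $\beta_i:=w_{i-1}\alpha_i$, so that we have $\Phi_w=\{\beta_1,\dots,\beta_m\}$. The next lemma is familiar from the theory of Mirkovi\'c-Vilonen polytopes \cite{Ka}.

\begin{lemma}\label{gallery}
For every $\ell\in\Gr$ we have $d_{w_i}(\ell)-d_{w_{i-1}}(\ell)=n_i\beta_i^\vee$ with $n_i\in\N$. Moreover, every element of $\Lambda\times\N^m$ occurs as $(d_1(\ell),n_1,\dots,n_m)$.
\end{lemma}

\begin{proof}
Let $u_\beta$ denote the root homomorphism for $\beta=\beta_i$. The groups ${}^{w_{i-1}}U$ and ${}^{w_i}U$ are the semidirect products of their intersection $N$ with the root subgroups for $\beta$ and $-\beta$. We may thus write $\ell=h\,t^{-\lambda}u_\beta(a)G(\Ocal)$ with $h\in N(K)$, $a\in K$ and $\lambda=d_{w_{i-1}}(\ell)$. If $a$ lies in $\Ocal$, we get $n_i=0$. Otherwise the identity
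\[\begin{pmatrix}1&a\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\a^{-1}&1\end{pmatrix}\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}\begin{pmatrix}a^{-1}&1\\-1&0\end{pmatrix}\]
gives the first assertion, with $n_i$ equal to the pole order of $a$.

Multiplying $\ell$ on the left by $u_\beta(K)$, we can give $a$ any value. This does not change $d_{w_j}(\ell)$ for $j<i$, as $\beta$ is a root of ${}^{w_j}U$. Hence we can prescribe $d_1(\ell),n_1,\dots,n_m$ one after another.
\end{proof}

\subsection{The generic position of two reductions}\label{position}$ $

From now on we fix standard parabolic subgroups $P,P'$ with Levi subgroups $M,M'$. We write $W^{P,P'}$ for the set of minimal length representatives of $W_M\backslash W/W_{M'}$.

\begin{lemma}\label{roots}
For $w\in W^{P,P'}$, we have the following statements:
\begin{enumerate}[label=(\arabic*)]
\item\label{r1} The sets $\Phi_M^+$ and $w\Phi_{M'}^+$ are contained in $\Phi^+\cap w\Phi^+$.
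\item\label{r2} The group $L_w:=M\cap{}^wM'$ is the Levi subgroup of a standard parabolic subgroup $R_w$, and its set of simple roots is $\Delta_M\cap w\Delta_{M'}$.
\item\label{r3} The set of roots of $P\cap{}^wP'$ is $(\Phi^+\cap w\Phi^+)\cup\Phi_{L_w}^-$.
\item\label{r4} The set of roots of $P\cap{}^wP'^-$ is $\Phi_w\cup\Phi_M^-\cup w\Phi_{M'}^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{r1} and \ref{r2}, see \cite[\S2.7]{Ca}. The roots of $P$, ${}^wP'$ and ${}^wP'^-$ form the sets $\Phi^+\cup\Phi_M^-$, $w\Phi^+\cup w\Phi_{M'}^-$ and $w\Phi^-\cup w\Phi_{M'}^+$. We obtain \ref{r3} and \ref{r4} by intersecting these sets with the help of \ref{r1}.
\end{proof}

\begin{defn}
Take $\nu\in\pi_1(M)$, $\nu'\in\pi_1(M')$ and a dominant $\mu\in\Lambda$.
\begin{enumerate}[label=(\arabic*)]
\item The stack $\Hk_\mu(\nu,\nu')$ classifies triples $(\Ecal_P,\Ecal'_{P'},\varphi)$. Here $\Ecal_P$ and $\Ecal'_{P'}$ are bundles under $P$ and $P'$ with semistable Levi bundles of degrees $\nu$ and $\nu'$. The map $\varphi\colon\Ecal'\to\Ecal$ is an isomorphism of the induced $G$-bundles over $X-x$, given by an element of $G(\Ocal_x)t^{-\mu}G(\Ocal_x)$ in trivializations over $\Ocal_x$.
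\item We write $\Hk^s_\mu(\nu,\nu')$ for the open substack where both Levi bundles are stable.
\item Such a triple has \emph{position} $w\in W^{P,P'}$ if, in some generic trivialization of $\Ecal_P$, the reduction $\varphi(\Ecal'_{P'})$ is the point $wP'$ of $(G/P')(F)$. We write $\Hk^w_\mu(\nu,\nu')$ for the locus of triples with position $w$.
\end{enumerate}
\end{defn}

By Proposition \ref{DS} and the Bruhat decomposition, the loci $\Hk_\mu^w(\nu,\nu')$ form a finite partition of $\Hk_\mu(\nu,\nu')$ into locally closed substacks.

For $\lambda,\lambda'\in\Lambda$, the notation $\Hk_\mu^w(\lambda,\lambda')$ always refers to the case $P=P'=B$, where semistability is vacuous. A point of this stack, together with a generic trivialization as above, amounts to a collection of points $\ell_y,\ell'_y\in G(K_y)/G(\Ocal_y)$, almost all trivial, such that $(\ell_x,\ell'_x)$ has type $\mu$, we have $\ell_y=\ell'_y$ for $y\neq x$, and
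\begin{equation}\label{adelic}
\lambda=\sum_y d_1(\ell_y),\qquad w\lambda'=\sum_y d_w(\ell'_y).
\end{equation}
Here we use the fact that a parabolic reduction at the generic point extends uniquely to $X$.

\section{Harder-Narasimhan strata of the Hecke stack}

We now prove our main result. In \S\ref{borel} we treat the case of Borel subgroups. We then construct in \S\ref{one side} semistable bundles with a Borel reduction of given degree, and show in \S\ref{twisting} how to impose semistability on both sides of a modification. These results are combined in \S\ref{classification}.

\subsection{The case of Borel subgroups}\label{borel}$ $

Let $Y$ be a closed $B$-stable subvariety of a product of flag varieties of $G$. We assume that $Y$ has a dense $B$-orbit $Y^\circ$ with separable orbit maps. This holds for Schubert varieties and for Bott-Samelson varieties of reduced expressions, where a subgroup of $U$ maps isomorphically onto $Y^\circ$. We write $\Mcal_Y$ for the stack of pairs $(\Ecal_B,f)$, where $f$ is a section of $\Ecal_B\times^BY\to X$ which generically lies in $\Ecal_B\times^BY^\circ$. For such a pair, we denote by $\Tcal_f$ the dual of $f^*\Omega_{(\Ecal_B\times^BY)/X}$. It is a vector bundle of rank $\dim Y$.

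\begin{lemma}\label{tangent}
Let $S\to\Bun_B$ be a smooth morphism from a connected variety, and put $Z:=S\times_{\Bun_B}\Mcal_Y$. The tangent space of $Z$ at a point $z=(s,f)$ has dimension $\dim S+\chi(\Tcal_f)$. If $Y$ is smooth, then $Z$ is smooth.
\end{lemma}

\begin{proof}
The variety $S$ is smooth, as $\Bun_B$ is smooth. Let $\mathfrak b_s$ be the adjoint bundle of the $B$-bundle at $s$. The infinitesimal action gives a map $\mathfrak b_s\to\Tcal_f$, which is generically surjective and hence surjective on $H^1$.

A first order deformation of the $B$-bundle is trivial on affine open subsets of $X$. The local extensions of $f$ therefore form a torsor under $\Tcal_f$, whose class is up to sign the image of the Kodaira-Spencer class in $H^1(\mathfrak b_s)$. Since $T_sS\to H^1(\mathfrak b_s)$ is surjective, we get an exact sequence
\[0\longrightarrow H^0(\Tcal_f)\longrightarrow T_zZ\longrightarrow T_sS\longrightarrow H^1(\Tcal_f)\longrightarrow0,\]
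which proves the first assertion. If $Y$ is smooth, then $\Tcal_f$ is the normal bundle of the section. The standard bound $\dim_zZ\geq\dim S+\chi(\Tcal_f)$ for relative Hilbert schemes \cite[\S I.2]{Ko} then gives the second assertion.
\end{proof}

\begin{prop}\label{borel case}
Take $w\in W$ and $\lambda,\lambda'\in\Lambda$. The stack $\Hk_\mu^w(\lambda,\lambda')$ is nonempty if and only if there exists $(n_\beta)\in\N^{\Phi_w}$ with
\begin{equation}\label{local}
w\lambda'-\lambda-\sum_{\beta\in\Phi_w}n_\beta\beta^\vee\ \in\ \Sigma(\mu).
\end{equation}
In this case its dimension is
\[(g-1)\dim(B\cap{}^wB)+\pair{\rho}{\mu-\lambda-\lambda'}+\max\sum_\beta n_\beta,\]
where the maximum is taken over all solutions of \eqref{local}.
\end{prop}

\begin{proof}
By \eqref{adelic}, a point of the stack satisfies
\[w\lambda'-\lambda=\bigl(d_w(\ell'_x)-d_w(\ell_x)\bigr)+\sum_y\bigl(d_w(\ell_y)-d_1(\ell_y)\bigr).\]
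Hence \eqref{local} is necessary by Proposition \ref{MV} and Lemma \ref{gallery}. Conversely, given a solution of \eqref{local}, the same results provide $\ell_x$ with $d_1(\ell_x)=\lambda$ and $d_w(\ell_x)=\lambda+\sum n_\beta\beta^\vee$, and then $\ell'_x$ with $d_w(\ell'_x)=w\lambda'$ such that $(\ell_x,\ell'_x)$ has type $\mu$. We get a point of the stack by taking all other $\ell_y$ trivial.

Let us compute the dimension for $\mu=0$. Take a reduced expression of $w$ as in Lemma \ref{gallery}, and let $Y\subseteq(G/B)^m$ be its Bott-Samelson variety. A point of $\Mcal_Y$ gives a chain of $B$-reductions $\Ecal^0,\dots,\Ecal^m$ of one $G$-bundle, which in a suitable generic trivialization are the points $w_iB$. Write $w_i^{-1}\lambda_i$ for the degree of $\Ecal^i$. By Lemma \ref{gallery} we have $\lambda_i=\lambda_{i-1}+n_i\beta_i^\vee$, and the locally constant function $(\lambda_0,n_1,\dots,n_m)$ on $\Mcal_Y$ has image $\Lambda\times\N^m$.

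Since $Y$ is a tower of $\mathbb P^1$-bundles, $\Tcal_f$ is an iterated extension of the line bundles associated to $\Ecal^i$ and the characters $-\alpha_i$. Using $\beta_i=-w_i\alpha_i=w_{i-1}\rho-w_i\rho$ and $\pair{w_{i-1}\rho}{\beta_i^\vee}=1$, we find that the $i$-th line bundle has degree
\[\pair{\beta_i}{\lambda_i}=\pair{w_{i-1}\rho}{\lambda_{i-1}}-\pair{w_i\rho}{\lambda_i}+n_i.\]
On the locus where $\lambda_0=\lambda$ and $\lambda_m=w\lambda'$, we thus obtain
\[\chi(\Tcal_f)=m(1-g)+\pair{\rho}{\lambda-\lambda'}+\sum_i n_i.\]
The degree $\lambda$ part of $\Bun_B$ has dimension $(g-1)\dim B-\pair{2\rho}{\lambda}$. By Lemma \ref{tangent}, the part of our locus with given $(n_i)$ has dimension
\[(g-1)(\dim B-m)-\pair{\rho}{\lambda+\lambda'}+\sum_i n_i.\]
The chain is determined by $\Ecal^0$ and $\Ecal^m$, so the map from our locus to $\Hk_0^w(\lambda,\lambda')$ is representable with a single point in each geometric fiber. This proves the formula for $\mu=0$.

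For general $\mu$, the reduction $\Ecal'_B$ induces a $B$-reduction of $\Ecal$ of degree $\lambda'-\sigma$ for some $\sigma\in\Sigma(\mu)$. By Proposition \ref{MV}, the locus with given $\sigma$ is fibered over $\Hk_0^w(\lambda,\lambda'-\sigma)$ with nonempty fibers of dimension $\pair{\rho}{\mu-\sigma}$. We obtain the desired formula by taking the maximum over $\sigma$.
\end{proof}

\subsection{Semistable bundles with a Borel reduction of given degree}\label{one side}$ $

\begin{prop}\label{existence}
Let $\lambda\in\Lambda$ be a lift of $\nu\in\pi_1(G)$.
\begin{enumerate}[label=(\arabic*)]
\item\label{e1} Assume either $g\geq1$ or $\fl{\nu}=\bar\nu$. If $\lambda$ is admissible, some semistable $G$-bundle has a $B$-reduction of degree $\lambda$.
\item\label{e2} Assume $g\geq2$. If $\lambda$ is strictly admissible, some stable $G$-bundle has a $B$-reduction of degree $\lambda$.
\end{enumerate}
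\end{prop}

\begin{proof}
We first prove \ref{e1} in the case $\fl{\nu}=\bar\nu$. As $\bar\nu-\lambda$ lies in $\N\Delta^\vee$, Proposition \ref{borel case} for $\mu=0$ and the longest element of $W$ gives a $G$-bundle with $B$-reductions of degrees $\lambda$ and $\bar\nu$. By the same proposition, the degree $\theta$ of any of its $B$-reductions satisfies $w\theta-\bar\nu\in\N\Phi_w^\vee$ for some $w\in W$. Since $\bar\nu$ is central and $w^{-1}\Phi_w$ consists of negative roots, $\theta$ is admissible. Hence the bundle is semistable.

We henceforth assume $g\geq1$ for \ref{e1}, and $g\geq2$ for \ref{e2}. Both assertions say that a certain open substack of $\Bun_B$ is nonempty, so we may take $k$ to be uncountable. Choose a smooth morphism from a nonempty connected variety $S$ to the degree $\lambda$ part of $\Bun_B$. We call $s\in S(k)$ \emph{bad} if the corresponding $B$-bundle $\Ecal_B$ induces a $G$-bundle $\Ecal$ which is not semistable, or not stable in the case \ref{e2}.

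For a bad point, $\Ecal$ has a reduction $\Ecal_Q$ to a proper standard parabolic subgroup $Q$, with Levi subgroup $L$ and a semistable Levi bundle of degree $\eta$, such that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item\label{i} $\pair{\alpha}{\bar\eta}>0$ for all $\alpha\in\Phi^+\setminus\Phi_L$;
\item\label{ii} we are in the case \ref{e2}, and $\bar\eta=\bar\nu$.
\end{enumerate}
Indeed, if $\Ecal$ is not semistable we take the canonical reduction. If $\Ecal$ is semistable but not stable, it has a $B$-reduction with $c_\alpha=0$ for some $\alpha$, and we take the induced reduction to the maximal parabolic subgroup for $\alpha$. Its Levi bundle has slope $\bar\nu$, and is semistable because each of its Borel reductions gives a $B$-reduction of $\Ecal$ of the same degree.

Let $w\in W^{B,Q}$ be the position of $\Ecal_B$ and $\Ecal_Q$. We claim that $w\neq1$. Otherwise $\lambda$ lifts $\eta$. The sum $\delta$ of the roots in $\Phi^+\setminus\Phi_L$ vanishes on $\Delta_L^\vee$ and is positive on the other simple coroots. Hence we have $\pair{\delta}{\bar\eta}=\pair{\delta}{\lambda}\leq0$, with strict inequality in the case \ref{e2}. This contradicts both \ref{i} and \ref{ii}.

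Now $\Ecal_Q$ defines a point $(\Ecal_B,f)$ of $\Mcal_Y$, where $Y$ is the closure of $BwQ/Q$. We claim that
\begin{equation}\label{negative}
\chi(\Tcal_f)<0.
\end{equation}
Take a generic trivialization of $\Ecal_B$ in which $\Ecal_Q$ is the point $wQ$. The point $wB$ defines a $B$-reduction of $\Ecal_Q$, whose degree $\theta$ is an admissible lift of $\eta$. The sheaf $\Tcal_f$ is contained in the vector bundle associated to this $B$-reduction and the representation $\mathfrak g/\mathfrak q$. Its generic fiber is the sum of the root spaces for the nonempty set
\[A:=\{\beta\in\Phi^-\setminus\Phi_L: w\beta\in\Phi^+\}.\]
A full $B$-stable flag in $\mathfrak g/\mathfrak q$ induces a filtration of $\Tcal_f$ whose nonzero graded pieces are subsheaves of line bundles of degrees $\pair{\beta}{\theta}$ for $\beta\in A$. Therefore we have $\deg\Tcal_f\leq\pair{\kappa}{\theta}$ with $\kappa:=\sum_{\beta\in A}\beta$.

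For $\alpha\in\Delta_L$, the root $w\alpha$ is positive. So if $\beta\in A$ satisfies $\pair{\beta}{\alpha^\vee}<0$, then $s_\alpha\beta$ also lies in $A$. Pairing each such $\beta$ with $s_\alpha\beta$, we find $\pair{\kappa}{\alpha^\vee}\geq0$. As $\theta$ is admissible, we obtain
\[\chi(\Tcal_f)\leq\pair{\kappa}{\theta}+|A|(1-g)\leq\pair{\kappa}{\bar\eta}+|A|(1-g).\]
In the case \ref{i} we have $\pair{\kappa}{\bar\eta}<0$ and $g\geq1$. In the case \ref{ii} we have $\pair{\kappa}{\bar\eta}=0$ and $g\geq2$. We thus establish \eqref{negative}.

There are finitely many choices for $Y$. For each of them, $S\times_{\Bun_B}\Mcal_Y$ is open in a relative Hilbert scheme, and hence is a countable union of schemes of finite type. By Lemma \ref{tangent} and \eqref{negative}, every bad point is the image of a point at which this scheme has dimension less than $\dim S$. The bad points therefore lie in a countable union of proper closed subsets of $S$. Since $k$ is uncountable, some point of $S(k)$ is not bad.
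\end{proof}

\begin{remark}
For $\GL_n$, results of this kind are due to Teixidor i Bigas \cite{Te} on a generic curve, and to Hitching-Zamora \cite{HZ} for $n=3$ over the complex numbers.
\end{remark}

\subsection{Simultaneous twists of two reductions}\label{twisting}$ $

Let us write $\Bun_{B_M}^\lambda$ for the stack of $B_M$-bundles of degree $\lambda$. The projections $B\to B_M$ and $B\to B_{M'}$, applied to the first and the second reduction, define morphisms
\[q\colon\Hk_\mu^w(\lambda,\lambda')\longrightarrow\Bun_{B_M}^\lambda\quad\text{and}\quad q'\colon\Hk_\mu^w(\lambda,\lambda')\longrightarrow\Bun_{B_{M'}}^{\lambda'}.\]

\begin{prop}\label{density}
For $w\in W^{P,P'}$, the preimage of every nonempty open substack under $q$ or $q'$ is dense in $\Hk_\mu^w(\lambda,\lambda')$.
\end{prop}

\begin{proof}
Take a $k$-point $z$ of $\Hk_\mu^w(\lambda,\lambda')$ and a $B_M$-bundle $\Fcal$ of degree $\lambda$. For the assertion on $q$, it suffices to find an irreducible family which contains $z$ and a point of $q^{-1}(\Fcal)$.

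Represent $z$ by a collection $(\ell_y,\ell'_y)$ as in \S\ref{position}, trivial outside a finite set $D$ containing $x$. For $y\in D$, choose representatives $b_y\in B(K_y)$ of $\ell_y$ and $b'_y\in{}^wB(K_y)$ of $\ell'_y$. Put $V:=U\cap{}^wU$.

Suppose that we are given an element $v\in V(K_x)$ and a $T$-bundle $\Lcal$ of degree $0$ with trivializations over $\Ocal_y$ for $y\in D$. We glue $\Lcal\times^TB$ on $X-D$ to the trivial bundles on the formal discs, using $b_y$ at $y\neq x$ and $vb_x$ at $x$. In the same way we glue $\Lcal\times^T{}^wB$ using $b'_y$ and $vb'_x$. The two induced $G$-bundles are identified over $X-D$. At $y\in D$, the identification is given by $b_y^{-1}b'_y$, regardless of $\Lcal$ and $v$. Hence it extends over $X-x$ and has type $\mu$ at $x$. The position is still $w$. The degrees are also unchanged, as $\Lcal$ has degree $0$ and $v$ lies in the unipotent radicals of both Borel subgroups. We have thus defined a point $z(\Lcal,v)$ of $\Hk_\mu^w(\lambda,\lambda')$. By the theorem of Beauville-Laszlo \cite{BL}, the construction works in families.

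Let $\Lcal_0$ be the trivial $T$-bundle, and let $\Lcal_1$ be the difference between the $T$-bundles induced by $\Fcal$ and $q(z)$. Choose an affine open subset $S$ of the abelian variety $\Pic^0(X)\otimes\Lambda$ which contains $\Lcal_0$ and $\Lcal_1$, and such that a Poincar\'e bundle is trivial on $D\times S$. Since $S$ is affine, the trivialization extends to the formal neighborhood of $D\times S$. After multiplying it by elements of $T(\Ocal_y)$, we may assume $z(\Lcal_0,1)=z$.

The $B_M$-bundles $\Fcal$ and $q(z(\Lcal_1,1))$ induce isomorphic $T$-bundles. Such an isomorphism lifts to an isomorphism of $B_M$-bundles over each of the affine schemes $X-x$ and $\operatorname{Spec}\Ocal_x$, because the lifts form a torsor under an iterated extension of line bundles. Therefore $\Fcal$ is obtained from $q(z(\Lcal_1,1))$ by multiplying the gluing element at $x$ by some $v_1\in U_M(K_x)$. As $U_M$ is normal in $B_M$, we may take this multiplication to be on the left. By Lemma \ref{roots} we have $U_M\subseteq V$, and consequently find $q(z(\Lcal_1,v_1))\simeq\Fcal$.

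The variety $V$ is an affine space, so there exists $v(s)\in V(K_x[s])$ with $v(0)=1$ and $v(1)=v_1$. The points $z(\Lcal,v(s))$ form the desired family over $S\times\mathbb A^1$.

The same argument applies to $q'$, with ${}^wB$ and ${}^wM'$ in place of $B$ and $M$, since Lemma \ref{roots} also gives ${}^wU_{M'}\subseteq V$.
\end{proof}

\subsection{A classification of nonempty strata}\label{classification}$ $

\begin{defn}
A \emph{numerical datum} for $(\mu,\nu,\nu')$ is a tuple $\mathbf d=(w,\lambda,\lambda',(n_\beta))$ consisting of an element $w\in W^{P,P'}$, admissible lifts $\lambda$ of $\nu$ and $\lambda'$ of $\nu'$, and a solution $(n_\beta)\in\N^{\Phi_w}$ of \eqref{local}. We say that $\mathbf d$ is \emph{strict} if both lifts are strictly admissible. We set
\[\dim\mathbf d:=(g-1)\dim(P\cap{}^wP')+\pair{\rho}{\mu-\lambda-\lambda'}+\pair{2\rho_{L_w}}{\lambda}+\sum_\beta n_\beta.\]
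\end{defn}

\begin{theorem}\label{main}
Take a dominant $\mu\in\Lambda$ and elements $\nu\in\pi_1(M)$, $\nu'\in\pi_1(M')$. If $g=0$, assume $\fl{\nu}=\bar\nu$ and $\fl{\nu'}=\bar\nu'$.
\begin{enumerate}[label=(\arabic*)]
\item\label{m1} The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Hk_\mu(\nu,\nu')$ is nonempty.
\item There exists a numerical datum for $(\mu,\nu,\nu')$.
\item The relation \eqref{criterion} holds for some $w\in W^{P,P'}$.
\end{enumerate}
\item\label{m2} If these conditions hold, the dimension of $\Hk_\mu(\nu,\nu')$ is the maximum of $\dim\mathbf d$ over all numerical data $\mathbf d$.
\item\label{m3} For $g\geq2$, the same statements hold for $\Hk_\mu^s(\nu,\nu')$, with strict numerical data and with $\fl{\nu}^s,\fl{\nu'}^s$ in \eqref{criterion}.
\end{enumerate}
\end{theorem}

\begin{proof}
For $w\in W^{P,P'}$ and lifts $\lambda,\lambda'$ of $\nu,\nu'$, we write
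\[\Ycal(w,\lambda,\lambda')\subseteq\Hk_\mu^w(\lambda,\lambda')\]
for the open substack where the induced $M$-bundle and $M'$-bundle are semistable. It is empty unless $\lambda$ and $\lambda'$ are admissible. If they are admissible, Proposition \ref{existence} for $M$ and $M'$ shows that semistability defines nonempty open substacks of $\Bun_{B_M}^\lambda$ and $\Bun_{B_{M'}}^{\lambda'}$. By Proposition \ref{density}, the stack $\Ycal(w,\lambda,\lambda')$ is then an intersection of two dense open substacks, and thus is dense in $\Hk_\mu^w(\lambda,\lambda')$.

Each $\Ycal(w,\lambda,\lambda')$ maps to $\Hk_\mu^w(\nu,\nu')$. Conversely, every point of $\Hk_\mu^w(\nu,\nu')$ arises in this way, as we see by refining the generic reductions $P$ and $wP'$ to $B$ and $wB$. Hence the first two conditions in \ref{m1} are equivalent by Proposition \ref{borel case}. Moreover, admissible lifts are of the form $\lambda=\fl{\nu}-a$ and $\lambda'=\fl{\nu'}-a'$ with $a\in\N\Delta_M^\vee$ and $a'\in\N\Delta_{M'}^\vee$. In these terms \eqref{local} reads
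\[w\fl{\nu'}-\fl{\nu}\ \in\ \Sigma(\mu)+\sum_{\beta\in\Phi_w}n_\beta\beta^\vee-a+wa'.\]
The last two conditions in \ref{m1} are therefore equivalent by Lemma \ref{roots}\ref{r4}.

For \ref{m2}, we fix $w$ and abbreviate $L=L_w$ and $R=R_w$. Let $\Zcal_R$ (resp.\ $\Zcal_B$) be the stack which classifies a point of $\Hk_\mu^w(\nu,\nu')$ together with a reduction of $\Ecal_P$ to $R$ (resp.\ $B$) having position $w$ with respect to $\Ecal'_{P'}$. We have representable morphisms
\[\coprod_{\lambda,\lambda'}\Ycal(w,\lambda,\lambda')\longrightarrow\Zcal_B\longrightarrow\Zcal_R\longrightarrow\Hk_\mu^w(\nu,\nu').\]
Lemma \ref{roots}\ref{r3} gives $B\cap{}^wP'\subseteq{}^wB$ and $P\cap{}^wP'\subseteq R$. Hence the reductions forgotten by the first and the last morphism are uniquely determined at the generic point of $X$, and these morphisms have a single point in each geometric fiber. In addition, the inclusion $L\subseteq{}^wP'$ yields $RwP'=BwP'$. The middle morphism is thus, up to nilpotents, a base change of $\Bun_{B_L}\to\Bun_L$.

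Let us call $\lambda$ \emph{deep} if it satisfies $\pair{\alpha}{\lambda}<2-2g$ for all $\alpha\in\Phi_L^+$. For a $B_L$-bundle of deep degree, the vector bundle associated to $\mathfrak l/\mathfrak b_L$ has vanishing $H^1$. So $\Bun_{B_L}^\lambda\to\Bun_L$ is smooth of relative dimension
\[e_\lambda=(1-g)|\Phi_L^+|-\pair{2\rho_L}{\lambda}.\]
By Proposition \ref{DS}, the open images of these morphisms cover $\Bun_L$. We thus find
\[\dim\Hk_\mu^w(\nu,\nu')=\sup_{\lambda\text{ deep},\ \lambda'}\bigl(\dim\Ycal(w,\lambda,\lambda')-e_\lambda\bigr).\]
By the density established above, Proposition \ref{borel case} and Lemma \ref{roots}\ref{r3}, the right side is the supremum of $\dim\mathbf d$ over the numerical data with the given $w$ and with deep $\lambda$.

It remains to remove the depth condition. For $\gamma\in\N\Delta_L^\vee$, Lemma \ref{roots}\ref{r2} shows that the substitution
\begin{equation}\label{shift}
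(\lambda,\lambda')\longmapsto(\lambda-\gamma,\ \lambda'-w^{-1}\gamma)
\end{equation}
takes numerical data to numerical data. It does not change $\dim\mathbf d$, because $\rho$, $w\rho$ and $\rho_L$ all take the value $1$ on $\Delta_L^\vee$. Taking $\gamma$ to be a large multiple of the sum of the positive coroots of $L$, we can make $\lambda$ deep. We thus obtain \ref{m2}; the supremum is attained because $\Hk_\mu(\nu,\nu')$ is of finite type.

Finally, the argument for \ref{m3} is identical, using Proposition \ref{existence}\ref{e2}.
\end{proof}

\begin{remark}
Theorem \ref{main} contains Theorem \ref{intro main}. The assumption for $g=0$ is harmless: every $M$-bundle on $\mathbb P^1$ is induced from $T$, so a semistable one of degree $\nu$ exists only if $\fl{\nu}=\bar\nu$.

Both the criterion and the dimension formula amount to finite computations. Indeed, the linear form $(\rho-\rho_M)-w(\rho-\rho_{M'})$ vanishes on the coroots of $L_w$ and is positive on all other coroots of $P\cap{}^wP'^-$. Hence there are only finitely many numerical data up to the substitutions \eqref{shift} with $\gamma\in\Z\Delta_{L_w}^\vee$.
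\end{remark}

When one of the two bundles is semistable, our criterion becomes an analogue of Mazur's inequality. It then has the same form as the criterion of \cite{CFS} and \cite{Vi} on the Fargues-Fontaine curve.

\begin{cor}\label{mazur}
Assume $g\geq1$ and $P=G$. The stack $\Hk_\mu(\nu,\nu')$ is nonempty if and only if $\nu'$ and $\nu+\mu$ have the same image in $\pi_1(G)$ and $\bar\nu+\mu-\bar\nu'$ is a nonnegative linear combination of simple coroots.
\end{cor}

\begin{proof}
We have $W^{G,P'}=\{1\}$ and $\mu\in\Sigma(\mu)\subseteq\mu-\N\Delta^\vee$. So \eqref{criterion} says that $\fl{\nu}+\mu-\fl{\nu'}$ equals $\sum m_\alpha\alpha^\vee$ with integers $m_\alpha$ which are nonnegative for $\alpha\in\Delta\setminus\Delta_{M'}$. The integrality is the condition on $\pi_1(G)$, which we now assume.

Write $\bar\nu+\mu-\bar\nu'=\sum e_\alpha\alpha^\vee$. For $\alpha\notin\Delta_{M'}$ we have $e_\alpha-m_\alpha\in[0,1)$, so $m_\alpha\geq0$ is equivalent to $e_\alpha\geq0$. If these inequalities hold, then $\sum_{\alpha\in\Delta_{M'}}e_\alpha\alpha^\vee$ is dominant for $M'$, as both $\bar\nu+\mu-\bar\nu'$ and $-\alpha^\vee$ for $\alpha\notin\Delta_{M'}$ are. Its coefficients are therefore nonnegative as well.
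\end{proof}

\begin{cor}\label{eisenstein}
Assume $g\geq1$. Let $Q$ be a standard parabolic subgroup with Levi subgroup $L$. Take an HN type $\nu\in\pi_1(M)$ for $L$ and an HN type $\nu'\in\pi_1(M')$ for $G$. Some $Q$-bundle induces an $L$-bundle of HN type $\nu$ and a $G$-bundle of HN type $\nu'$ if and only if \eqref{criterion} holds with $\mu=0$ for some $w\in W^{P,P'}$.
\end{cor}

\begin{proof}
We have $P\subseteq Q$, and the reductions of a $Q$-bundle to $P$ correspond to the reductions of its $L$-bundle to $P\cap L$. By Proposition \ref{HN}, the $Q$-bundles in question correspond to the points of $\Hk_0(\nu,\nu')$. Hence the assertion follows from Theorem \ref{main}.
\end{proof}

\section{An explicit classification for vector bundles}

In this section we take $G=\GL_n$ and $\mu=(\mu_1\geq\dots\geq\mu_n)$. We prove a combinatorial lemma in \S\ref{preorders} and apply it in \S\ref{inequalities} to express \eqref{criterion} by inequalities.

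\subsection{Lattice points and preorders}\label{preorders}$ $

For $\xi\in\Z^n$ and a subset $I$ of $[n]=\{1,\dots,n\}$, we put
\[\xi(I):=\sum_{m\in I}\xi_m\quad\text{and}\quad h(I):=\mu_1+\dots+\mu_{|I|}.\]
The function $h$ is submodular, meaning that $h(I\cup J)+h(I\cap J)\leq h(I)+h(J)$. The set $\Sigma(\mu)$ consists of the vectors $\sigma\in\Z^n$ with $\sigma(I)\leq h(I)$ for all $I$ and with equality for $I=[n]$. The following lemma is a form of Frank's discrete separation theorem \cite{Fr}, for which we give a direct proof.

\begin{lemma}\label{sandwich}
Let $\preceq$ be a preorder on $[n]$, and let $C$ be the monoid generated by the vectors $e_m-e_{m'}$ with $m\preceq m'$. A vector $\xi\in\Z^n$ lies in $\Sigma(\mu)+C$ if and only if we have $\xi(I)\leq h(I)$ for every upper set $I$, with equality for $I=[n]$.
\end{lemma}

\begin{proof}
The condition is necessary, as each generator of $C$ has a nonpositive sum on every upper set.

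For the converse, we first reduce to the case of a partial order. Refine $\preceq$ by totally ordering each equivalence class. For every class with least element $m_0$ and every other element $m$ of the class, add $N(e_{m_0}-e_m)$ to $\xi$. These vectors are invertible in $C$, so the desired conclusion is not affected. The sums over the old upper sets are unchanged, while the sum over each new upper set decreases by at least $N$. For large $N$, the hypothesis thus holds for the refined order.

Now let $\preceq$ be a partial order. Among the vectors $\sigma\in\xi-C$ which satisfy the inequalities for all upper sets, choose one that maximizes $\sum_I\sigma(I)$, where $I$ runs over the upper sets. We call an upper set \emph{tight} if it satisfies $\sigma(I)=h(I)$. By submodularity, tight sets are closed under unions and intersections. For $m\prec m'$, the vector $\sigma-e_m+e_{m'}$ must violate some inequality by maximality. Hence some tight set contains $m'$ but not $m$.

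Take a maximal chain $\emptyset=I_0\subset\dots\subset I_l=[n]$ of tight sets and put $J_i:=I_i\setminus I_{i-1}$. No two elements of $J_i$ are comparable; otherwise a tight set $I$ separating them would let us insert $I_{i-1}\cup(I\cap I_i)$ into the chain. So for every $A\subseteq[n]$, the set $I_{i-1}\cup(A\cap J_i)$ is an upper set, and we find
\[\sigma(A\cap J_i)\leq h\bigl(I_{i-1}\cup(A\cap J_i)\bigr)-h(I_{i-1})\leq h(A\cap I_i)-h(A\cap I_{i-1}).\]
Summing over $i$ gives $\sigma(A)\leq h(A)$. Therefore $\sigma$ lies in $\Sigma(\mu)$.
\end{proof}

\subsection{Inequalities for modifications and extensions}\label{inequalities}$ $

A point of $\Hk_\mu(\nu,\nu')$ now consists of two filtered vector bundles
\[0=\Ecal_0\subset\dots\subset\Ecal_a=\Ecal\quad\text{and}\quad0=\Ecal'_0\subset\dots\subset\Ecal'_b=\Ecal'\]
with semistable graded pieces, together with a modification of type $\mu$. We write $r_i,\nu_i$ for the rank and the slope of $\Ecal_i/\Ecal_{i-1}$, and $r'_j,\nu'_j$ for those of $\Ecal'_j/\Ecal'_{j-1}$. The slopes need not be in descending order.

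\begin{theorem}\label{GLn}
Assume that $g\geq1$, or that $g=0$ and all slopes are integers. The stack $\Hk_\mu(\nu,\nu')$ is nonempty if and only if we have $\sum r'_j\nu'_j-\sum r_i\nu_i=\sum\mu_m$ and there exists an $a\times b$ matrix $(n_{ij})$ of nonnegative integers with the following properties:
\begin{enumerate}[label=(\roman*)]
\item Its row sums are $r_i$ and its column sums are $r'_j$.
\item For every staircase $Y$ we have
\begin{equation}\label{staircase}
\sum_j\ce{q_j\nu'_j}-\sum_i\fl{p_i\nu_i}\ \leq\ \mu_1+\dots+\mu_p,
\end{equation}
where $p_i:=\sum_{j:(i,j)\in Y}n_{ij}$, $q_j:=\sum_{i:(i,j)\in Y}n_{ij}$ and $p:=\sum p_i$.
\end{enumerate}
For $g\geq2$, the same criterion holds for $\Hk^s_\mu(\nu,\nu')$ if we replace $\fl{p_i\nu_i}$ by $\ce{p_i\nu_i}-1$ whenever $0<p_i<r_i$, and $\ce{q_j\nu'_j}$ by $\fl{q_j\nu'_j}+1$ whenever $0<q_j<r'_j$.
\end{theorem}

\begin{proof}
Partition $[n]$ into consecutive intervals $A_i$ of lengths $r_i$, and also into consecutive intervals $A'_j$ of lengths $r'_j$. The elements $w\in W^{P,P'}$ are the permutations such that $w$ is increasing on each $A'_j$ and $w^{-1}$ is increasing on each $A_i$. They correspond bijectively to the matrices in (i), by $n_{ij}=|A_i\cap wA'_j|$.

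For distinct $m\in A_i\cap wA'_j$ and $m'\in A_{i'}\cap wA'_{j'}$, the vector $e_m-e_{m'}$ is a root of $P\cap{}^wP'^-$ exactly when $i\leq i'$ and $j\geq j'$. These inequalities define a preorder on $[n]$, whose upper sets are the sets
\[I=\bigcup_{(i,j)\in Y}A_i\cap wA'_j\]
for staircases $Y$. Here $I\cap A_i$ consists of the first $p_i$ elements of $A_i$, while $w^{-1}I\cap A'_j$ consists of the last $q_j$ elements of $A'_j$. By definition, the first $p_i$ entries of $\fl{\nu}$ on $A_i$ add up to $\fl{p_i\nu_i}$, and the last $q_j$ entries of $\fl{\nu'}$ on $A'_j$ add up to $\ce{q_j\nu'_j}$. Hence the left side of \eqref{staircase} is $\xi(I)$ for $\xi=w\fl{\nu'}-\fl{\nu}$.

We now deduce the first assertion from Theorem \ref{main} and Lemma \ref{sandwich}. The second assertion follows in the same way, since the modified terms are the corresponding sums for $\fl{\nu}^s$ and $\fl{\nu'}^s$.
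\end{proof}

\begin{proof}[Proof of Theorem \ref{intro extension}]
Given a short exact sequence, the HN filtrations of $\Dcal$ and $\Fcal$ together define a filtration of $\Ecal$ with semistable graded pieces of ranks $r_i$ and slopes $\nu_i$. Conversely, such a filtration yields a short exact sequence whose outer terms have the prescribed polygons. We take the second filtration to be the HN filtration of $\Ecal$ and apply Theorem \ref{GLn} with $\mu=0$.
\end{proof}

\begin{example}
Take $g\geq2$, $a=2$, $b=1$ and $\mu=0$. There is only one matrix, and the only nontrivial staircase is $\{(2,1)\}$. The criterion for $\Hk^s_0(\nu,\nu')$ reads $\fl{r_2\nu'_1}+1\leq r_2\nu_2$, which is equivalent to $\nu_1<\nu_2$. We thus recover, in every characteristic, the existence of stable extensions of stable bundles conjectured by Lange and proved by Russo-Teixidor i Bigas \cite{RT}.
\end{example}

\begin{example}
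Let us examine two pairs of polygons which Hong \cite[\S3.3]{Ho2} considers on the Fargues-Fontaine curve. In both cases $\mu$ has four entries equal to $-1$ and all other entries equal to $0$, so that we ask for an inclusion $\Ecal'\subset\Ecal$ with cokernel $k(x)^{\oplus4}$. We assume $g\geq1$.

First take $(r_i)=(4,4)$, $(\nu_i)=(\frac54,\frac34)$, $(r'_j)=(5,3)$ and $(\nu'_j)=(\frac35,\frac13)$. For the matrix $\left(\begin{smallmatrix}1&3\\4&0\end{smallmatrix}\right)$, the nontrivial inequalities come from the staircases $\{(2,1)\}$ and $\{(1,1),(2,1)\}$. They read $3-3\leq0$ and $3-1-3\leq-1$, so the desired inclusion exists.

Next take $(r_i)=(3,4)$, $(\nu_i)=(\frac43,\frac34)$, $(r'_j)=(2,3,2)$ and $(\nu'_j)=(1,\frac13,0)$. The staircase $\{(2,1)\}$ forces $n_{21}=0$, which leaves the matrices
\[\begin{pmatrix}2&1&0\\0&2&2\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}2&0&1\\0&3&1\end{pmatrix}.\]
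For the first matrix, the staircase $\{(1,1),(2,1),(2,2)\}$ would require $0\leq-1$. For the second matrix, the staircase $\{(1,1),(2,1),(2,2),(2,3)\}$ would require $-2\leq-3$. Hence no such inclusion exists. In both cases the outcome on $X$ is the same as on the Fargues-Fontaine curve.
\end{example}

\begin{thebibliography}{BFH+}

\bibitem[Al]{Al} R.~Alvarenga, \emph{Hall algebras and graphs of Hecke operators for elliptic curves}, Israel J. Math. \textbf{239} (2020).

\bibitem[AM]{AM} R.~Alvarenga and L.~Mo\c{c}o, \emph{Hall algebras and Hecke modifications of vector bundles}, arXiv:2506.00186.

\bibitem[BR]{BR} E.~Ballico and B.~Russo, \emph{Exact sequences of semistable vector bundles on algebraic curves}, Bull. London Math. Soc. \textbf{32} (2000), 537--546.

\bibitem[BL]{BL} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 335--340.

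\bibitem[Be]{Be} K.~Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. \textbf{301} (1995), 281--305.

\bibitem[BFH+]{BFH} C.~Birkbeck, T.~Feng, D.~Hansen, S.~Hong, Q.~Li, A.~Wang, and L.~Ye, \emph{Extensions of vector bundles on the Fargues-Fontaine curve}, arXiv:1705.00710.

\bibitem[Bo]{Bo} D.~Boozer, \emph{Moduli spaces of Hecke modifications for rational and elliptic curves}, arXiv:1805.11184.

\bibitem[Ca]{Ca} R.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[CFS]{CFS} M.~Chen, L.~Fargues, and X.~Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. \textbf{9} (2021).

\bibitem[CT]{CT} M.~Chen and J.~Tong, \emph{Weakly admissible locus and Newton stratification in $p$-adic Hodge theory}, arXiv:2203.12293.

\bibitem[Ch]{Ch} A.~Chirvasitu, \emph{Bundle-extension inverse problems over elliptic curves}, arXiv:2407.07344.

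\bibitem[DS]{DS} V.~Drinfeld and C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. \textbf{2} (1995), 823--829.

\bibitem[Fr]{Fr} A.~Frank, \emph{An algorithm for submodular functions on graphs}, Ann. Discrete Math. \textbf{16} (1982), 97--120.

\bibitem[HV]{HV} P.~Hamacher and E.~Viehmann, \emph{Irreducible components of minuscule affine Deligne-Lusztig varieties}, Algebra Number Theory \textbf{12} (2018).

\bibitem[He]{He} J.~Heinloth, \emph{Hilbert-Mumford stability on algebraic stacks and applications to $\mathcal G$-bundles on curves}, arXiv:1609.06058.

\bibitem[HZ]{HZ} G.~H.~Hitching and A.~Zamora, \emph{Segre invariants of principal bundles over a curve}, arXiv:2604.22465.

\bibitem[Ho1]{Ho1} S.~Hong, \emph{Extensions of vector bundles on the Fargues-Fontaine curve II}, arXiv:2203.12838.

\bibitem[Ho2]{Ho2} S.~Hong, \emph{On nonemptiness of Newton strata in the $B_{\mathrm{dR}}^+$-Grassmannian for $\GL_n$}, arXiv preprint, 2022.

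\bibitem[Ka]{Ka} J.~Kamnitzer, \emph{Mirkovi\'c-Vilonen cycles and polytopes}, Ann. of Math. \textbf{171} (2010), 245--294.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[La]{La} H.~Lange, \emph{Zur Klassifikation von Regelmannigfaltigkeiten}, Math. Ann. \textbf{262} (1983), 447--459.

\bibitem[LL]{LL} F.~Lin and T.~Lysek, \emph{The locally free locus of Quot schemes on $\mathbb P^1$}, arXiv:2512.13386.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[RT]{RT} B.~Russo and M.~Teixidor i Bigas, \emph{On a conjecture of Lange}, J. Algebraic Geom. \textbf{8} (1999), 483--496.

\bibitem[Sc]{Sc} S.~Schieder, \emph{The Harder-Narasimhan stratification of the moduli stack of $G$-bundles via Drinfeld's compactifications}, arXiv:1212.6814.

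\bibitem[Sl]{Sl} E.~Schlesinger, \emph{Extensions of vector bundles on $\mathbb P^1$}, Comm. Algebra \textbf{28} (2000).

\bibitem[Te]{Te} M.~Teixidor i Bigas, \emph{Stratification of the moduli space of vector bundles}, Pacific J. Math. \textbf{332} (2024), 385--393.

\bibitem[Vi]{Vi} E.~Viehmann, \emph{On Newton strata in the $B_{\mathrm{dR}}^+$-Grassmannian}, Duke Math. J. \textbf{173} (2024).

\bibitem[Zh]{Zh} X.~Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, in: Geometry of moduli spaces and representation theory, IAS/Park City Math. Ser. \textbf{24}, Amer. Math. Soc., 2017.

\end{thebibliography}

\end{document}
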